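# Automorphisms with λ₁ > λ₂ come from tori, and the Dinh–Sibony problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an automorphism of a compact Kähler manifold $X$ of dimension $n\ge3$ whose first dynamical degree exceeds its second. We prove that $X$ is an equivariant modification of a cyclic quotient of a complex torus. This solves the problem of Dinh and Sibony on commutative automorphism groups of maximal rank, including the rationally connected case. It also describes all cohomologically hyperbolic automorphisms of Kähler threefolds, and proves the Kawaguchi–Silverman conjecture for those defined over $\overline{\mathbb Q}$.

## 1. Introduction

Manifolds are connected. For an automorphism $f$ of a compact Kähler manifold $X$, the dynamical degree $\lambda_k(f)$ is the spectral radius of $f^*$ on $H^{k,k}(X)$.

**Theorem A.** *Let $\dim X=n\ge 3$ and $\lambda_1(f)>\lambda_2(f)$. Then there are a complex torus $A$, a finite cyclic group $\Gamma$ acting on $A$ freely outside a finite set, and a bimeromorphic morphism $X\to A/\Gamma$ with the following property. Every automorphism of $X$ commuting with $f$ descends to $A/\Gamma$ and is induced by an affine automorphism of $A$.*

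The statement fails for $n=2$, where every automorphism of positive entropy has $\lambda_1>\lambda_2=1$. It also fails for $\lambda_1=\lambda_2>1$: take the product of such a surface automorphism with the identity of a curve of genus two.

Dinh and Sibony [DS] proved that a commutative group of automorphisms whose nontrivial elements all have positive entropy is free of rank at most $n-1$. They asked for a classification of the case of equality when $n\geq3$; see [Di, Problem 1.5].

**Theorem B.** *Let $n\ge3$, and let $G\cong\mathbb Z^{n-1}$ act on $X$ with every nontrivial element of positive entropy. Then there is a $G$-equivariant bimeromorphic morphism $X\to A/\Gamma$ as in Theorem A, and every element of $G$ is induced by an affine automorphism of $A$.*

**Corollary C.** *The conclusion of Theorem A holds for every automorphism of a compact Kähler threefold with $\lambda_1\ne\lambda_2$.*

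**Corollary D.** *Let $f$ be an automorphism of a smooth projective variety of dimension $n\geq 3$ over $\overline{\mathbb Q}$, with $\lambda_1>\lambda_2$ or $\lambda_{n-1}>\lambda_{n-2}$. Then the Kawaguchi–Silverman conjecture holds for $f$: every point with Zariski dense orbit has arithmetic degree $\lambda_1(f)$. This includes all threefold automorphisms with $\lambda_1\neq\lambda_2$.*

### Previous results

For projective $X$, D.-Q. Zhang [Z1] proved the birational form of Theorem B when $X$ is not rationally connected. He also treated the case where $K_X+\Delta$ is pseudoeffective for a $G$-periodic klt boundary $\Delta$. See [HTZ] for refinements and [Li] for a recent account. In the Kähler case there were results under minimality hypotheses [Z2], and Zhong [Zho] treated threefolds that are not rationally connected.

Rationally connected examples exist [OT], and that case was open in every dimension $n\ge3$. For commuting pairs on threefolds, the reduction in [Le, §8] stops at the first singular model.

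For a single threefold automorphism, Lo Bianco [LB] constrained the action on cohomology. The case $\lambda_1>\lambda_2$ of Corollary D is known [SXY]. The case $\lambda_{n-1}>\lambda_{n-2}$ is the new one.

### The idea

Our starting point is the method of Lesieutre [Le, §4], which builds on an observation of Truong [Tr]. The leading eigenclass $D$ is nef, satisfies $D^2=0$, and has an irrational eigenvalue. Lesieutre plays these properties against the rational classes supplied by an extremal contraction.

We play them against the first Chern classes of subsheaves of $\Omega_X$ (Lemma 3.1(c) and §5). This forces $\Omega_X$ to be an iterated extension of unitary flat bundles away from the periodic subvarieties. The expanded factor then produces a holomorphic 1-form on a cyclic cover, and the Albanese map finishes the proof. The use of eigenvalues to kill Chern numbers goes back to [DS, Z1].

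### Conventions and standard facts

Subvarieties are irreducible. The letter $C$ denotes a constant that may change from line to line.

**(F1)** The sequence $\lambda_k$ is log-concave, $\lambda_0=\lambda_n=1$, and $\lambda_k(f^{-1})=\lambda_{n-k}(f)$. The topological entropy is $\log\max_k\lambda_k$ (Gromov–Yomdin). If a dominant map $h$ semiconjugates $f$ to $g$, then
$$\lambda_k(f)=\max_j\lambda_j(g)\,\lambda_{k-j}(f|h),$$
where the relative degrees are at least $1$ and $\lambda_0(f|h)=1$ [DNT]. In particular, generically finite semiconjugacies preserve dynamical degrees.

**(F2)** A $(1,1)$-class $\alpha$ is nef if and only if $\alpha\cdot V\cdot\omega^{\dim V-1}\ge0$ for all positive-dimensional subvarieties $V$ and all Kähler classes $\omega$. A nef class with $\alpha^n>0$ is big [DP]. If $\xi,\eta$ are nef and $\xi^n>n\xi^{n-1}\eta$, then $\xi-\eta$ is big [Po].

**(F3)** If a closed positive $(1,1)$-current has zero generic Lelong number along $V$, its class is pseudoeffective on a resolution of $V$. A big class contains a Kähler current with analytic singularities [De2]. For a nef and big class $\alpha$, the singular set can be taken to be $\operatorname{Null}(\alpha)$, the union of the positive-dimensional $V$ with $\alpha^{\dim V}\cdot V=0$ [Bo, CT].

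## 2. A nef and big class

Until the end of §7 we assume the hypotheses of Theorem A. We may replace $f$ by an iterate whenever convenient.

Put $a=\lambda_1(f)$. By log-concavity, $1\le\lambda_k\le\lambda_2<a$ for $k\ge2$. Since $a>1$ is an algebraic unit, it is irrational. By Perron–Frobenius there is a nef class $D\ne0$ with $f^*D=aD$.

Write $H^{1,1}(X,\mathbb R)=W\oplus W'$, where the eigenvalues of $f^*$ have modulus $<1$ on $W$ and modulus $\ge1$ on $W'$. No eigenvalue on $H^{k,k}$, $k\geq 2$, has modulus $\ge a$. Hence
$$D\cdot W'=0,\qquad D^2=0,\qquad D\cdot c=0 \tag{2.1}$$
for every invariant class $c\in H^{k,k}$ with $k\ge1$. If also $k<n$ and $B\in W$, then $c\cdot B^{n-k}=c\cdot(f^{m*}B)^{n-k}\to0$. Therefore
$$c\cdot\beta^{n-k}=0\qquad\text{for all }\beta\in\mathbb RD\oplus W. \tag{2.2}$$

Fix a Kähler class $\kappa$. For $m\ge1$ write
$$\kappa_m=(f^{-m})^*\kappa=B_m+R_m,\qquad B_m\in W,\quad R_m\in W'.$$
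Then $\|R_m\|\le Cm^b$ for some fixed $b$.

**Lemma 2.1.** *The space $\mathbb RD\oplus W$ contains a big class.*

*Proof.* Choose $H_m=Cm^b\kappa$ so that $\eta=R_m+H_m$ is nef. For $t\geq0$ put $\xi=tD+\kappa_m+H_m$, so that $\xi-\eta=tD+B_m$. By (2.1), $\xi^n-n\xi^{n-1}\eta$ is an affine function of $t$ with slope
$$nD(\kappa_m+H_m)^{n-1}-n(n-1)D(\kappa_m+H_m)^{n-2}H_m.$$
The first term is at least $nD\kappa_m^{n-1}=na^mD\kappa^{n-1}>0$. The second is $O((\lambda_2+\varepsilon)^m)$, because $\lambda_j(f^{-1})\le\lambda_2$ for $j\le n-2$. So the slope is positive for large $m$. Take $t$ large and apply (F2). ∎

Call a $(1,1)$-class *hyperbolic* if it lies in the sum of the generalized eigenspaces for eigenvalues of modulus $\ne1$.

**Lemma 2.2.** *Let $V\subsetneq X$ be a positive-dimensional subvariety with $f^k(V)=V$. Then $f^k|_V$ has zero entropy. Every hyperbolic class pulls back to zero on every compact Kähler manifold mapping holomorphically to $V$.*

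*Proof.* Apply functorial principalization to the ideal of $V$ and pass to an iterate. We obtain an equivariant Kähler modification of $X$ with a smooth invariant prime divisor $E$ mapping onto $V$. We work on this modification, which has the same dynamical degrees. Thus $D\cdot E=0$, as in (2.1).

Let $\beta=t_0D+B$, with $B\in W$, be big. For a small Kähler class $\omega$, the class $\beta-\omega$ contains a closed positive current. Let $\sigma$ be its generic Lelong number along $E$. By (F3), $(\beta-\sigma E-\omega)|_E$ is pseudoeffective. Pulling back by $f^m$ gives
$$f^{m*}\omega\cdot E\cdot\omega^{n-2}\le(f^{m*}B-\sigma E)\cdot E\cdot\omega^{n-2}=O(1)\qquad(m\ge0).$$
So $\lambda_1(f|_E)=1$. By (F1), $f|_E$ has zero entropy and all its eigenvalues on $H^{1,1}(E)$ have modulus one. Hence $f|_V$ has zero entropy, and hyperbolic classes vanish on $E$.

Any compact Kähler manifold $V'$ mapping to $V$ is dominated by a Kähler resolution of a component of $V'\times_VE$. Pullback by a surjective map of compact Kähler manifolds is injective on cohomology. This proves the last assertion. ∎

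Let $Z$ be the union of all positive-dimensional proper periodic subvarieties, and put $U=X\setminus Z$.

**Proposition 2.3.** *There is a nef and big class $\alpha\in\mathbb RD\oplus W$ with $\operatorname{Null}(\alpha)=Z$. In particular, $Z$ is a proper analytic subset.*

*Proof.* Take a big class $\beta=t_0D+B$ with $B\in W$. After scaling, $\beta-\kappa$ contains a closed positive current that is smooth outside a proper analytic set $Z_0$. By Noetherianity,
$$Z_\infty:=\bigcap_{j\ge0}f^{-j}(Z_0)=\bigcap_{j=0}^Jf^{-j}(Z_0)$$
for some $J$, and $f(Z_\infty)=Z_\infty$.

Consider classes $S=[V]\cdot\omega_1\cdots\omega_{d-1}$, where the $\omega_i$ are nef and $V\not\subset Z_\infty$ has dimension $d\ge1$. We allow $V=X$. This family of classes is invariant under $f^{\pm1}$, and $|y\cdot S|\le C\|y\|\,\kappa\cdot S$ for every $(1,1)$-class $y$. The constants below are independent of $S$ and $m$.

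There is $j\le J$ with $f^j(V)\not\subset Z_0$. By (F3), $f^{j*}(\beta-\kappa)\cdot S\ge0$. Hence
$$\kappa\cdot S\le Cf^{j*}\kappa\cdot S\le C\big(D\cdot S+|f^{j*}B\cdot S|\big).$$
Choose $r<1$ larger than the spectral radius of $f^*|_W$. Then
$$|f^{j*}B\cdot S|=|f^{(j+m)*}B\cdot f^{m*}S|\le Cr^m\,\kappa\cdot f^{m*}S=Cr^m\,\kappa_m\cdot S.$$
It follows that
$$|R_m\cdot S|\le Cm^b\,D\cdot S+Cm^br^m\,\kappa_m\cdot S.$$
Fix $m$ with $Cm^br^m\le\frac12$, and then $t\ge Cm^b$. The class $\alpha=tD+B_m$ satisfies
$$\alpha\cdot S\ge\tfrac12\,\kappa_m\cdot S. \tag{2.3}$$

By Lemma 2.2, $\alpha$ vanishes on resolutions of subvarieties of $Z_\infty$. So $\alpha$ is nef by (F2). Applying (2.3) repeatedly gives $\alpha^d\cdot V\ge2^{-d}\kappa_m^d\cdot V>0$ for $V\not\subset Z_\infty$. Thus $\alpha$ is big and $\operatorname{Null}(\alpha)\subset Z$. Lemma 2.2 gives the reverse inclusion. ∎

## 3. Contracting $Z$, and the irrationality lemma

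Resolve a Kähler current in $\alpha$ that is singular exactly along $Z$, and subtract a small exceptional divisor. This gives a Kähler modification $\pi:M\to X$, an isomorphism over $U$, on which
$$\alpha=\omega+\Delta,\qquad\Delta=\sum e_iE_i,\quad e_i\in\mathbb Q_{>0}.$$
Here we omit $\pi^*$ from the notation, $\omega$ is a Kähler class, and $\bigcup E_i=M\setminus U$ has simple normal crossings. We also write $\omega$ for a Kähler form in this class. We do not need $f$ to lift to $M$. The case $Z=\emptyset$ is allowed.

By Lemma 2.2, $\alpha|_{E_i}=D|_{E_i}=0$. Thus
$$\alpha\cdot E_i=D\cdot E_i=0,\qquad\alpha^k=\alpha\,\omega^{k-1}\quad(k\ge1). \tag{3.1}$$
Moreover, $-\Delta|_{E_i}=\omega|_{E_i}$ is ample. By Grauert's criterion [Gr], the connected components of $M\setminus U$ can be contracted to points. We obtain a normal compact space $Y\supset U$ with $Y\setminus U$ finite. The contraction is constant on the fibres of $\pi$, so it factors through a morphism $X\to Y$.

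Let $\mathcal N\subset H^{1,1}(M,\mathbb R)$ be the span of the $E_i$. It is the kernel of $H^2(M,\mathbb R)\to H^2(U,\mathbb R)$.

**Lemma 3.1.**

(a) *The classes $E_i$ are linearly independent.*

(b) *Every pseudoeffective class $x$ is congruent modulo $\mathcal N$ to a pseudoeffective class $y$ with $y\,\omega^{n-1}\le x\,\alpha^{n-1}$.*

(c) *Let $x$ be an integral $(1,1)$-class with $xD\alpha^{n-2}=0$. Then $x^2\alpha^{n-2}\le0$, with equality only if $x\in\mathcal N$.*

*Proof.* The form $q(x,y)=xy\,\omega^{n-2}$ has signature $(1,h^{1,1}-1)$. By (3.1), $q(\alpha,\alpha)>0$ and $q(\alpha,\mathcal N)=0$. So $q$ is negative definite on $\mathcal N$.

(a) A linear relation equates the classes of two effective divisors $\Delta_1,\Delta_2$ without common components. Then $q(\Delta_1,\Delta_1)=q(\Delta_1,\Delta_2)\ge0$. So both classes vanish, and hence both divisors vanish.

(b) From a positive current in $x$, subtract its divisorial components along the $E_i$. Let $y$ be the resulting class. By (F3), $q(y,\Delta)\ge0$. Therefore
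$$x\alpha^{n-1}=y\alpha^{n-1}=q(y,\omega+\Delta)\ge y\omega^{n-1}.$$

(c) Write $x=y+e$, with $e\in\mathcal N$ and $q(y,\mathcal N)=0$. Each $y|_{E_i}$ is primitive, so the Hodge index theorem on $E_i$ gives $y^2E_i\omega^{n-3}\le0$. By (3.1),
$$x^2\alpha^{n-2}=y^2(\omega+\Delta)\omega^{n-3}\le q(y,y).$$
Also $q(y,D)=xD\alpha^{n-2}=0$ and $q(D,D)=0$. So $q(y,y)\le0$, with equality only if $y=sD$ for some $s\in\mathbb R$.

In that case choose $k\geq 1$ such that $f^k$ fixes every component of $Z$. On $X$ we get
$$(f^{k*}-1)\pi_*x=s(a^k-1)D.$$
The left side is integral. A nonzero integral class cannot be an eigenvector of $f^*$ for the irrational eigenvalue $a$. Hence $s=0$. ∎

Everything in this section remains valid when $(\alpha,\omega)$ is replaced by $(\alpha+tD,\omega+tD)$ with $t\ge0$.

For a coherent sheaf $F$ on $M$ put $\deg F=c_1(F)\alpha^{n-1}$. We call the resulting notion of slope stability *$\alpha$-stability*. For $0<s\le1$, the class
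$$\alpha_s=\alpha-s\Delta=(1-s)\alpha+s\omega$$
is Kähler, and (3.1) gives
$$\alpha_s^{n-1}=(1-s^{n-1})\alpha^{n-1}+s^{n-1}\omega^{n-1}. \tag{3.2}$$

## 4. Unitary flat bundles on $U$

Let $P$ be a unitary flat bundle on $U$. Let $\bar P$ be the sheaf on $M$ of its locally bounded holomorphic sections; this is Deligne's extension. Diagonalizing the local monodromies shows that $\bar P$ is locally free. Where $M\setminus U=\{z_1\cdots z_k=0\}$, it has an orthogonal holomorphic frame $v_l$ with
$$|v_l|=\prod_i|z_i|^{b_{li}},\qquad0\le b_{li}<1. \tag{4.1}$$

**Lemma 4.1.**

(a) *Every holomorphic section of $P$ on $U$ is parallel.*

(b) *We have $c_1(\bar P)\in\mathcal N$, and every subsheaf of $\bar P$ has degree $\le0$.*

(c) *The space $H^1(U,P)$ is finite-dimensional. Every class in it has a Dolbeault representative that is bounded with respect to $\omega$ and the flat metric.*

*Proof.* (a) For a section $v$, the function $|v|^2$ is plurisubharmonic. It extends across the finite set $Y\setminus U$ by the Grauert–Remmert extension theorem, so it is constant. Then $dd^c|v|^2=0$ gives $\nabla v=0$.

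(b) The class $c_1(\bar P)$ vanishes on $U$, so it lies in $\mathcal N$. Let $I\subset\bar P$ have rank $k$, and let $v$ be the image in $\bigwedge^k\bar P$ of a local generator of $\det I$. The function $\log|v|$ is plurisubharmonic on $U$ and locally bounded above on $M$, so it extends as a plurisubharmonic function. Hence $-c_1(I)$ is pseudoeffective.

(c) Embed $Y$ near each point of $Y\setminus U$, with that point at the origin, and put $\tau=|z|^2$. For small $r>0$, let $N\subset M$ be the preimage of $\{\tau<r\}$. The function $\tau$ exhibits $U$ as strongly 1-concave. Since $1<n-1$, the Andreotti–Grauert theorems [AG] say that $H^1(U,P)$ is finite-dimensional and restricts injectively to the complement of $\{\tau\le r'\}$, for $0<r'<r$.

We claim that $H^2_c(N,\bar P)=0$. Since $-\Delta$ is ample on $M\setminus U$, for small $r$ there is a function $\rho$ on $N$, locally of the form $\sum e_i\log|z_i|^2+C^\infty$, with $dd^c\rho\ge c\omega$ for some $c>0$. By (4.1), for small $\varepsilon>0$, the sheaf $K_M\otimes\bar P^*$ consists exactly of the holomorphic $P^*$-valued $n$-forms that are locally $L^2$ with weight $e^{-\varepsilon\rho}$.

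With this weight, $P^*$ is Nakano positive on $N\cap U$, and $N\cap U$ admits a complete Kähler metric. So Demailly's $L^2$ existence theorem for $(n,q)$-forms [De1] applies, and we can argue as in Nadel's vanishing theorem. Applied on coordinate balls, the theorem shows that the weighted $L^2_{\rm loc}$ Dolbeault complex is a fine resolution of $K_M\otimes\bar P^*$. Applied on $N\cap U$, with an extra weight that is a rapidly increasing convex function of $\tau$, it gives
$$H^q(N,K_M\otimes\bar P^*)=0\qquad(q\ge1).$$
Since $n-2\ge1$, Serre duality proves the claim.

Now let $\beta$ be a smooth $\bar\partial$-closed $P$-valued $(0,1)$-form on $U$. Choose a smooth function $\chi$ equal to $0$ near $M\setminus U$ and to $1$ outside a compact subset of $N$. By the claim, $\bar\partial(\chi\beta)=\bar\partial\gamma$ for a smooth $\bar P$-valued form $\gamma$ with compact support in $N$. The form $\chi\beta-\gamma$ is closed and smooth on $M$, hence bounded by (4.1). It agrees with $\beta$ outside some $\{\tau\le r'\}$, so it represents the same class. ∎

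The next lemma is a form of the equality case of the Bogomolov–Gieseker inequality. More general statements are due to Chen [Ch] for normal Kähler spaces and to Jinnouchi [Ji] for nef and big classes. We give a direct proof in our setting.

We use the theorem of Bando and Siu [BS]; see also [SW] for the Chern–Weil formula. Let $Q$ be a reflexive sheaf that is stable for a Kähler form $\sigma$. Then $Q$ has a Hermite–Einstein metric on its locally free locus. If $\Theta$ is its curvature, then
$$2\operatorname{ch}_2(Q)\,\sigma^{n-2}\le\frac{c_1(Q)^2\sigma^{n-2}}{\operatorname{rk}Q}, \tag{4.2}$$
$$\int|\Theta|^2\sigma^n\le-c\operatorname{ch}_2(Q)\,\sigma^{n-2}+c'\,\frac{(c_1(Q)\sigma^{n-1})^2}{\sigma^n}. \tag{4.3}$$
The constants $c,c'>0$ depend only on $n$ and $\operatorname{rk}Q$.

**Lemma 4.2.** *Let $Q$ be a reflexive sheaf on $M$ that is $\alpha$-stable, and $\alpha_s$-stable for all small $s>0$. Suppose that $c_1(Q)\in\mathcal N$ and $\operatorname{ch}_2(Q)\alpha^{n-2}=0$. Then $Q|_U$ is a unitary flat bundle.*

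*Proof.* **Step 1: a flat limit.** Write the current $\omega+(1-s)[\Delta]$ as $\sigma_s+dd^c\psi_s$, where $\sigma_s$ is a Kähler form in $\alpha_s$. Replace $\psi_s$ by its regularized maximum with a very negative constant. This gives Kähler forms $\omega_s\in\alpha_s$ that equal $\omega$ on any given compact subset of $U$ once $s$ is small.

Let $U^\circ\subset U$ be the locus where $Q$ is locally free. Let $h_s$ be a Hermite–Einstein metric for $\omega_s$. By (4.3), the $L^2$ norm of its curvature tends to $0$. By $\varepsilon$-regularity and Uhlenbeck compactness [Uh, Na], the curvature tends to $0$ locally uniformly on $U^\circ$, and the following holds along a sequence $s\to0$. There are a unitary flat bundle $P$ on $U^\circ$ and smooth isometries $\gamma_s:(Q,h_s)\to P$, defined on an exhaustion of $U^\circ$, under which the Chern connections converge in $C^\infty_{\rm loc}$ to the flat connection.

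**Step 2: a nonzero map $Q\to P$.** Fix a smooth metric $h_0$ on $Q|_{U^\circ}$, and put
$$u_s=\log\operatorname{tr}(h_0^{-1}h_s)=\log|\gamma_s|^2.$$
The curvature bounds give $dd^cu_s\ge-C_K\omega$ on each compact $K\subset U^\circ$, for small $s$. We claim that there is a compact $K_0\subset U^\circ$ such that, for every such $K$ and all small $s$,
$$\sup_Ku_s\le\sup_{K_0}u_s+C_K. \tag{4.4}$$

The set $\Sigma=Y\setminus U^\circ$ is analytic of codimension at least $3$. Embed $Y$ near a point $y\in\Sigma$, with $y=0$. Choose a linear subspace $\Lambda$ of codimension $n-2$ and a small ball $\mathbb B$ with $\Lambda\cap\Sigma\cap\bar{\mathbb B}=\{0\}$. For $x$ in a small neighbourhood $O_y$ of $y$, the sets $(x+\Lambda)\cap Y\cap\partial\mathbb B$ lie in a fixed compact set $K_y\subset U^\circ$. So $(x+\Lambda)\cap\Sigma\cap\mathbb B$ is compact and analytic, hence finite.

For $x\in O_y\cap U^\circ$, choose a hyperplane $\Lambda'\subset\Lambda$ such that $x+\Lambda'$ misses this finite set. For $x'$ near $x$, the analytic sets $(x'+\Lambda')\cap Y\cap\mathbb B$ have no isolated points and stay in a fixed compact subset of $U^\circ$. On them, the maximum principle for $u_s+C|z|^2$ gives $u_s(x')\le\sup_{K_y}u_s+C$. Cover $\Sigma$ by finitely many $O_y$. Let $K_0$ be the union of the corresponding $K_y$ and of $Y\setminus\bigcup O_y$. This proves (4.4).

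Rescale $\gamma_s$ so that $\sup_{K_0}|\gamma_s|=1$. By (4.4) and elliptic estimates, a subsequence converges to a nonzero holomorphic map $\varphi:Q|_{U^\circ}\to P$.

**Step 3: $\varphi$ is an isomorphism.** Since $\pi_1(U^\circ)=\pi_1(U)$, the flat bundle $P$ extends to $U$. So does $\varphi$, by Hartogs' theorem.

Let $\mathcal G$ be the direct image of $\mathcal Hom(Q,\bar P)$ on $Y$. Then $\varphi$ extends to a section of $\mathcal G^{**}$, and $\mathcal G^{**}/\mathcal G$ is supported on $Y\setminus U$. Hence $\varphi$ has poles of finite order along $M\setminus U$. It therefore defines a map $Q\to\bar P(k\Delta)$ for a suitable $k$.

Its image has degree $\le0$ by Lemma 4.1(b). Since $Q$ is $\alpha$-stable of degree zero, $\varphi$ is injective. The two sheaves have the same rank, and the divisor of $\det\varphi$ has degree zero. Every prime divisor meeting $U$ has positive degree. So $\varphi|_U$ is an isomorphism in codimension one, and hence everywhere by reflexivity. ∎

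## 5. The cotangent bundle

Say that a bundle on $U$ is *flat-filtered* if it has a filtration by subbundles with unitary flat quotients. We may always take these quotients irreducible.

**Proposition 5.1.** *The bundle $\Omega_U$ is flat-filtered.*

*Proof.* Put $\mathcal E=\pi^*\Omega_X$ and $\delta(F)=c_1(F)D\alpha^{n-2}$. Since $n\ge3$, (2.1) and (2.2) give
$$\deg\mathcal E=\delta(\mathcal E)=\operatorname{ch}_2(\mathcal E)\alpha^{n-2}=0.$$

**Step 1: finiteness.** There is a constant $C$ such that $C\omega-c_1(F)$ is pseudoeffective for all subsheaves $F\subset\mathcal E$. To see this, give $\det F$ the singular metric induced by a fixed metric on $\mathcal E$. By Lemma 3.1(b), the classes $c_1(F)$ with $\deg F$ above a given bound form a bounded set modulo $\mathcal N$. These classes are integral, and $\mathcal N$ is a rational subspace. Hence:

$(*)$ *Subsheaves of $\mathcal E$ whose degree is above a given bound have only finitely many first Chern classes modulo $\mathcal N$.*

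**Step 2: $\delta(F)\le0$ for every $F\subset\mathcal E$.** Let $F'=\pi_*F\subset\Omega_X$. Then $c_1(F)\equiv\pi^*c_1(F')$ modulo $\mathcal N$. Each $(f^{-m})^*F'$ is again a subsheaf of $\Omega_X$. The pseudoeffectivity bound of Step 1, applied on $X$, gives
$$\delta(F)=c_1\big((f^{-m})^*F'\big)\cdot(f^{-m})^*(D\alpha^{n-2})\le Ca^{-m}\,\kappa\cdot D\cdot(f^{-m})^*\alpha^{n-2}.$$
The right side tends to $0$, because $\lambda_{n-2}(f^{-1})=\lambda_2<a$.

**Step 3: a filtration.** Replacing $\alpha$ by $\alpha+tD$ leaves $\delta$ unchanged, and changes $\deg$ to $\deg+(n-1)t\delta$. By $(*)$ and Step 2, for large $t$ this replacement ensures that
$$F\subset\mathcal E,\quad\deg F\ge0\quad\Longrightarrow\quad\delta(F)=0. \tag{5.1}$$

Define $0=F_0\subset\dots\subset F_l=\mathcal E$ inductively. Take $Q_i=F_i/F_{i-1}$ to be a saturated subsheaf of $\mathcal E/F_{i-1}$ of maximal slope, and of minimal rank among those. It exists by $(*)$. The $Q_i$ are $\alpha$-stable and their slopes do not increase. So $\deg F_i\ge0$, and (5.1) gives $\delta(Q_i)=0$ for all $i$.

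By $(*)$, the slopes of the subsheaves of $Q_i$ of smaller rank are bounded away from the slope of $Q_i$. Their $\omega$-slopes are bounded above. By (3.2), $Q_i$ is therefore $\alpha_s$-stable for small $s$. The same stability statements hold for $Q_i^{**}$.

**Step 4: equality in Bogomolov–Gieseker.** Let $x_i=c_1(Q_i)$, and let $C_i$ be the effective codimension-two cycle of $Q_i^{**}/Q_i$. Then $\operatorname{ch}_2(Q_i)=\operatorname{ch}_2(Q_i^{**})-[C_i]$. Apply (4.2) with $\sigma\in\alpha_s$, let $s\to0$, and use Lemma 3.1(c):
$$0=2\operatorname{ch}_2(\mathcal E)\alpha^{n-2}\le\sum_i\frac{x_i^2\alpha^{n-2}}{\operatorname{rk}Q_i}-2\sum_iC_i\cdot\alpha^{n-2}\le0.$$
Equality holds term by term. So $x_i\in\mathcal N$ by Lemma 3.1(c), and $\operatorname{ch}_2(Q_i^{**})\alpha^{n-2}=0$. Also $C_i$ misses $U$, because $\operatorname{Null}(\alpha)=Z$. By Lemma 4.2, $P_i=Q_i^{**}|_U$ is unitary flat.

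**Step 5: the $F_i|_U$ are subbundles.** On $U$ we have $Q_i=P_i$ outside an analytic set $S$ of codimension at least $3$. Suppose that $F_{i-1}|_U$ is locally free. On a small ball $\mathbb B\subset U$ we have $H^1(\mathbb B\setminus S,\mathcal O)=0$ by Scheja's theorem. So $0\to F_{i-1}\to F_i\to P_i\to0$ splits over $\mathbb B\setminus S$. The sheaf $F_i$ is saturated in $\mathcal E$, hence reflexive. Thus $F_i\cong F_{i-1}\oplus P_i$ over $\mathbb B$. Induction on $i$ finishes the proof. ∎

## 6. Splitting off the expanded direction

By Lemma 4.1(a) and Schur's lemma, a nonzero holomorphic map between irreducible unitary flat bundles on $U$ is a constant multiple of a parallel isometry.

**Lemma 6.1.** *After replacing $f$ by an iterate, $\Omega_U$ has an $f$-invariant filtration by subbundles $G_i$ with irreducible unitary flat quotients $P_i=G_i/G_{i-1}$.*

*Proof.* We prove this, by induction on the rank, for any flat-filtered bundle $\mathcal G$ with an isomorphism $f^*\mathcal G\cong\mathcal G$.

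Let $P$ be irreducible unitary flat, and let $P\to\mathcal G$ be nonzero. Take the first step of a given flat filtration that contains the image. Then $P$ maps isomorphically onto the corresponding quotient. So the image is a subbundle, $\mathcal G/P$ is flat-filtered, and only finitely many $P$ occur in this way up to isomorphism.

Pullback by $f$ permutes these $P$. After iteration we may fix one of them together with an isomorphism $f^*P\cong P$. Then $f$ acts on the nonzero finite-dimensional space $\operatorname{Hom}(P,\mathcal G)$. The image of an eigenvector is an invariant subbundle. Apply induction to the quotient. ∎

The action of $f$ on $P_i$ multiplies norms by a constant $w_i>0$. That is, $|f^*v|(x)=w_i\,|v|(f(x))$ for local sections $v$.

**Lemma 6.2.** *There is an index $j$ with $\operatorname{rk}P_j=1$ and $w_j\ge\sqrt a$, such that $w_i<1$ for all $i\ne j$.*

*Proof.* By (F1) and Newhouse's theorem [Ne], $f$ has an ergodic measure $\mu$ of entropy $\log a$. Since $\lambda_0<\lambda_1>\lambda_2$, de Thélin's theorem [dT] says that its complex Lyapunov exponents satisfy
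$$\chi_1\ge\tfrac12\log a,\qquad0>\chi_2\ge\dots\ge\chi_n.$$
By Lemma 2.2, $f|_Z$ has zero entropy, so $\mu(U)=1$.

The exponents, counted with multiplicity, are those of the graded pieces $P_i$, with the metrics induced by a smooth metric on $X$. These metrics are comparable to the flat ones on compact subsets of $U$. By Poincaré recurrence, all the exponents of $P_i$ therefore equal $\log w_i$. ∎

**Proposition 6.3.** *The unitary flat line bundle $L=P_j$ embeds in $\Omega_U$.*

*Proof.* First let $P$ be any unitary flat bundle on $U$ with an isometric holomorphic action of $f$. We show that the spectral radius of $f^*$ on $H^1(U,P)$ is at most $\sqrt a$.

By Lemma 4.1(c), every class has a representative $\beta$ that is bounded with respect to $\omega$. Write $\kappa$ also for a Kähler form on $X$. Then
$$\int_U|f^{m*}\beta|_\kappa^2\,\kappa^n\le C\int_Uf^{m*}\omega\wedge\kappa^{n-1}\le C\,f^{m*}[\pi_*\omega]\cdot\kappa^{n-1}=O\big((a+\varepsilon)^m\big).$$
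The $L^2_{\rm loc}$ Dolbeault complex computes $H^1(U,P)$, which is finite-dimensional. So the map from closed forms to their classes is continuous in $L^2_{\rm loc}$. This gives the bound.

It follows that, for $i<j$, the spectral radius of $f^*$ on $H^1(U,P_i\otimes L^*)$ is at most
$$\frac{w_i}{w_j}\sqrt a\le w_i<1.$$
By the long exact sequences of the filtration, $H^1(U,G_{j-1}\otimes L^*)$ has no nonzero invariant element. The class of the equivariant extension
$$0\to G_{j-1}\to G_j\to L\to0$$
is invariant. So the extension splits. ∎

## 7. Proof of Theorem A

**A cover with a 1-form.** If $H^1(X,\mathbb R)\ne0$, put $U_1=U$. Otherwise Lemma 3.1(a) gives $H^1(U,\mathbb R)=0$, so $H_1(U,\mathbb Z)$ is finite. In that case let $U_1\to U$ be the finite cyclic cover defined by the monodromy of $L$. Since $f^*L\cong L$ as flat bundles, $f$ lifts to $U_1$. In both cases $U_1$ carries a nonzero holomorphic 1-form; in the second case it comes from Proposition 6.3. Let $\Gamma_1$ be the deck group.

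By the Grauert–Remmert theorem, the cover extends to a finite normal cover of $X$. Let $\tilde X$ be its functorial resolution. This is a compact Kähler manifold, and $f$ lifts to an automorphism $\tilde f$ with the same dynamical degrees. Let $\tilde X\to Y_1\to Y$ be the Stein factorization. Then $Y_1\setminus U_1$ is finite and $Y=Y_1/\Gamma_1$.

On an isolated singularity of dimension $n$, holomorphic $p$-forms with $p\le n-2$ extend from the smooth locus to any resolution [vSS, Theorem 1.3]. Hence $q:=h^0(\tilde X,\Omega^1_{\tilde X})>0$.

**The Albanese map.** Let $h:\tilde X\to T$ be the Albanese map, and let $f_T$ be the induced affine automorphism of $T$.

The bundle $\Omega_{U_1}$ is flat-filtered, and the proof of Lemma 4.1(a) applies on $U_1$. So the top nonzero graded component of a nonzero holomorphic 1-form is parallel, and the form has no zeros on $U_1$. Hence $h$ is a submersion on $U_1$, and in particular $h$ is surjective.

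If $q<n$, then (F1) gives
$$\lambda_2(\tilde f)\ge\lambda_1(f_T)\,\lambda_1(\tilde f|h)\ge\max\{\lambda_1(f_T),\lambda_1(\tilde f|h)\}=\lambda_1(\tilde f),$$
which is false. So $q=n$, and $h$ is a local isomorphism on $U_1$.

Let $t_1,\dots,t_n$ be the eigenvalues of the linear part of $f_T$, ordered by decreasing modulus. Then $|t_1\cdots t_k|^2=\lambda_k(f_T)=\lambda_k(f)$, so $|t_1|>1>|t_2|$. Take a constant Kähler form on $T$ for which the expanding and contracting subspaces are orthogonal. Its class is hyperbolic, and so is its pullback to $\tilde X$. The components of $\tilde X\setminus U_1$ are periodic. By Lemma 2.2 applied to $\tilde f$, the map $h$ sends each of them to a point.

Thus $h$ factors through a map $Y_1\to T$, which is finite and unramified outside a finite set. By purity of the branch locus it is étale. So $Y_1$ is a torus.

**Lifting automorphisms.** Let $\Pi$ be the group of all lifts of elements of $\Gamma_1$ to the universal cover $\mathbb C^n$ of $Y_1$. Let $\Pi_0$ be its subgroup of translations. It is characteristic, since it consists of the elements whose centralizer has finite index. Put $A=\mathbb C^n/\Pi_0$ and $\Gamma=\Pi/\Pi_0$. Then $Y=A/\Gamma$, and $\Gamma$ is cyclic and acts freely outside a finite set.

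An automorphism $g$ commuting with $f$ preserves $Z$, so it descends to $Y$. The universal cover of $U$ is the complement of a discrete set in $\mathbb C^n$, with deck group $\Pi$. A lift of $g|_U$ extends by Hartogs' theorem to an automorphism of $\mathbb C^n$. It normalizes $\Pi$, and hence $\Pi_0$. So it descends to an automorphism of $A$, which is necessarily affine. ∎

## 8. Consequences

**Proof of Theorem B.** By [DS, Theorems 4.3 and 4.7], there are nef classes $L_1,\dots,L_n$ with $L_1\cdots L_n>0$ and characters $\nu_i:G\to\mathbb R_{>0}$ with $g^*L_i=\nu_i(g)L_i$. Moreover, $(\log\nu_i)_i$ embeds $G$ as a lattice in the hyperplane $\sum x_i=0$ of $\mathbb R^n$.

A nonzero intersection number $L_1^{k_1}\cdots L_n^{k_n}$ forces $\prod\nu_i^{k_i}=1$, and hence $k_1=\dots=k_n=1$. The class $H=\sum L_i$ is nef and big. So $CH-\kappa$ and $C\kappa-H$ are pseudoeffective for a Kähler class $\kappa$ and large $C$. We may therefore compute dynamical degrees with $H$:
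$$\lambda_k(g)=\lim_{m\to\infty}\big(g^{m*}H^k\cdot H^{n-k}\big)^{1/m}=\max_{|I|=k}\prod_{i\in I}\nu_i(g).$$
The lattice contains an element $g$ with $\nu_i(g)<1$ for all $i\ge2$. For this element, $\lambda_1(g)=\nu_1(g)>\lambda_2(g)$. Apply Theorem A to $g$, which commutes with all of $G$. ∎

**Proof of Corollary C.** In dimension three, passing to $f^{-1}$ exchanges $\lambda_1$ and $\lambda_2$. Apply Theorem A to $f$ or to $f^{-1}$. ∎

**Proof of Corollary D.** Apply §7 over $\mathbb C$ to $f$ or to $f^{-1}$. The algebraic set $Z$ is stable under $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q})$, so it is defined over $\overline{\mathbb Q}$. Hence so are the finite étale cover $U_1\to U$, the lift of an iterate of $f$, the variety $\tilde X$, and its Albanese map.

We obtain generically finite surjective morphisms $X\leftarrow\tilde X\to T$ over $\overline{\mathbb Q}$, equivariant for an iterate of $f$, with $T$ an abelian variety. The conjecture is invariant under iteration and under such morphisms [MZ, §2]. It holds for affine automorphisms of abelian varieties [Si]. ∎
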